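\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\on}[1]{\operatorname{#1}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ddb}{i\partial\bar\partial}

\begin{document}
\title{Canonical Divisors and Level Structures\\
for Variations of Hodge Structure}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $U$ be a smooth irreducible quasi-projective complex variety of dimension
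$d\geq1$ and let $\VV$ be a polarized integral variation of Hodge structure of
rank $r$ on $U$, a \emph{variation} for short. We denote its monodromy group by
$\Gamma\subset\on{GL}(r,\ZZ)$ and the image of $\Gamma$ in $\on{GL}(r,\ZZ/n)$
by $\Gamma_n$. We say that $\VV$ has \emph{level $n$} if $\Gamma_n$ is trivial,
and that $\VV$ is \emph{generically immersive} if its period map is an
immersion at some point. Let $X$ be a smooth projective compactification of $U$
whose boundary $D$ is a simple normal crossing divisor. If $\VV$ is generically
immersive, then $K_X+D$ is big \cite{Zu}, but $X$ may well be rational. We call
$U$ of \emph{general type} if $K_X$ itself is big, and the \emph{volume} of $U$
is that of $K_X$. Our main result is

\begin{theorem}\label{main}
For all positive integers $r$ and $v$ there is a number $n_0(r,v)$ with the
following property. Every variety which carries a generically immersive
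variation of rank $r$ and level $n\geq n_0(r,v)$ is of general type and has
volume at least $v$.
\end{theorem}

The bound does not depend on the variety, nor on the weight or the
polarization. It has to depend on the rank, see Remark~(\ref{dwork}).

For arithmetic quotients of a bounded symmetric domain, general type at high
level goes back to Mumford \cite{Mu}. Curves in these quotients were treated by
Nadel \cite{Na} and by Hwang and To \cite{HT}, and arbitrary subvarieties by
Brunebarbe \cite{Br1} and Cadorel \cite{Cad}. There the bounds are uniform
because all the varieties in question map to level covers of one algebraic
variety. Quotients of non-classical period domains are not algebraic
\cite{GRT}, and the known results for general variations concern one pair
$(U,\VV)$ at a time. Deng \cite{De} showed that some finite \'etale cover of
$U$ is of general type. The result closest to ours is due to Brunebarbe
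\cite[Theorem~1.1]{Br2}: if the period map has discrete fibres, then all
subvarieties of the level-$p$ cover $U(p)$ have volume at least $v$, for all
primes $p$ outside a finite set which depends on $U$, $\VV$ and $v$. As far as
we know, it was open whether the dependence on $(U,\VV)$ can be removed. For
abelian varieties one can bound the order of a single torsion point. This was
done by Looper and Yap \cite{LY} over curves and, in the case of real
multiplication, by Memariansorkhabi \cite{Me} in terms of the volume of the
base. We do not treat that question here.

We shall prove a more precise statement. Let $w(x,y)$ be a non-trivial element
of the free group on two letters. A group \emph{satisfies the law $w$} if
$w(a,b)=1$ for all its elements $a,b$. By $L=\bigotimes_p\det F^p$ we denote
the Griffiths ($\QQ$-)line bundle of $\VV$ on $X$.

\begin{theorem}\label{law}
There are positive numbers $\eps(r)$ and $n_0(r,v,w)$ with the following
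property. Let $\VV$ be generically immersive of rank $r$ and assume that
$\Gamma_n$ satisfies the law $w$ for some $n\geq n_0(r,v,w)$. Then
$K_X-\eps(r)L$ is big, and $U$ is of general type with volume at least $v$.
\end{theorem}

Theorem~(\ref{main}) is the case $w=x$. The first assertion is an Arakelov
inequality without a boundary term; the corresponding inequality for $K_X+D$
is proved in \cite{Br2}. We note three consequences.

\begin{corollary}\label{cor1}
If the period map of $\VV$ has discrete fibres and $n\geq n_0(r,v)$, then all
irreducible subvarieties of positive dimension of the level-$n$ cover $U(n)$
are of general type and have volume at least $v$.
\end{corollary}

For moduli spaces of polarized Calabi--Yau manifolds, for instance, the level
which is needed depends only on the middle Betti number.

\begin{corollary}\label{cor2}
If $\VV$ has level $n\geq\max(3,n_0(r,1))$ and its period map is not constant,
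then $U$ dominates a variety of general type of positive dimension. In
particular $X$ does not have Kodaira dimension $0$.
\end{corollary}

\begin{corollary}\label{cor3}
If $\VV$ is generically immersive and $U$ has volume less than $v$, then
$\Gamma_\ell$ is not solvable for any prime $\ell\geq\ell_0(r,v)$.
\end{corollary}

We do not try to show that $aL-bD$ is positive, since we know no uniform way of
doing this. Instead we prove a Schwarz lemma which does not see the boundary
(Theorem~(\ref{schwarz})) and apply it, as Wu and Yau \cite{WY} do in the case
of negative holomorphic curvature, to twisted K\"ahler--Einstein metrics. If the
level is large, then the monodromy over a large ball in the target is amenable.
Over such a ball the Hodge form is dominated by the differential of a bounded
$1$-form. This combines two ideas of Gromov \cite{G1}, \cite{G2}. The main step
is to glue these forms by a partition of unity whose energy is small compared
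with that of the period map (Proposition~(\ref{partition})). Since minimal
models can be singular, we need a recent theorem of Guo, Song and Sturm
\cite{GSS}, which is stated as Theorem~(\ref{gss}).

\section{The Hodge metric}

We begin with some standard facts, for which we refer to \cite{Sch},
\cite{CKS} and \cite[Section~2]{Br2}. The local monodromies of $\VV$ around $D$
are quasi-unipotent. If they are unipotent, the Hodge bundles $F^p$ extend to
subbundles of Deligne's canonical extension, and this defines $L$ on $X$. In
general $L$ is a $\QQ$-line bundle which pulls back to this extension on a
cover with unipotent local monodromies. It is compatible with pull-back by
morphisms $(X',U')\to(X,U)$ of normal crossing compactifications. It is nef,
and it is big if $\VV$ is generically immersive. The Hodge norm of a local
generator of a multiple of $L$, as well as the inverse of this norm, is bounded
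by a power of the logarithm of the distance to $D$. On $U$ the Chern form of the
Hodge metric is $\omega/2\pi$, where
$$
\omega=i\on{tr}(\theta\wedge\theta^*)\geq0
$$
and $\theta$ is the Higgs field.

Let $S$ be the space of positive definite quadratic forms $q$ on $\RR^r$ with
the invariant metric $ds^2=\frac14\on{tr}((q^{-1}dq)^2)$. If
$\dist(q,q')\leq R$, then the associated norms differ by a factor of at most
$e^R$. The Hodge metric defines an equivariant map $\tilde f:\tilde U\to S$ on
the universal cover, and hence a map
$$
f:U\longrightarrow\Gamma\backslash S
$$
to a metric space. In a flat frame $\frac12q^{-1}dq=-(\theta+\theta^*)$. Hence
$\tilde f^*ds^2$ is the pseudo-metric whose K\"ahler form is $\omega$. We write
$|\zeta|_\omega$ for the length of a tangent vector $\zeta$ in this
pseudo-metric.

To a complete flag $W=(W_1\subset\dots\subset W_{r-1})$ in $\RR^r$ we associate
the Busemann function
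$$
b_W(q)=\sum_{j=1}^{r-1}\log\det(q|_{W_j}),
$$
which is well defined up to an additive constant.

\begin{lemma}\label{busemann}
The function $b=b_W\circ\tilde f$ satisfies
\begin{equation}\label{bineq}
|db(\zeta)|\leq 2r^{3/2}|\zeta|_\omega,\qquad \ddb b\geq 2r^{-2}\omega.
\end{equation}
\end{lemma}

\begin{proof}
The differential of the $j$-th summand of $b_W$ is $\on{tr}(\Pi_jq^{-1}dq)$,
where $\Pi_j$ is the orthogonal projection onto $W_j$. Its norm is $2\sqrt j$,
and the first inequality follows.

For the second we restrict to a disc with coordinate $z$ and write
$\theta=B\,dz$. Then $\omega=|B|^2\,i\,dz\wedge d\bar z$, where $|B|$ is the
Hilbert--Schmidt norm. The flat connection is
$\nabla'+\nabla''+\theta+\theta^*$, where $\nabla'+\nabla''$ is unitary and
$\nabla''B=0$. A flat generator $u$ of $\bigwedge^jW_j$ satisfies
$\nabla'u=-\theta u$ and $\nabla''u=-\theta^*u$. Therefore
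$$
\partial_z|u|^2=-2\langle Bu,u\rangle,\qquad
\partial_z\partial_{\bar z}|u|^2=2|Bu|^2+2|B^*u|^2.
$$
In an orthonormal basis adapted to $W$ at the point under consideration this
gives
$$
\partial_z\partial_{\bar z}\log|u|^2
=2\sum_{k\leq j<l}\left(|B_{lk}|^2+|B_{kl}|^2\right).
$$
Let $B=B_0+B_1$ be the decomposition into the diagonal and the off-diagonal
part. Summing over $j$ we find $\partial_z\partial_{\bar z}b\geq2|B_1|^2$.

Now number the non-zero Hodge summands by increasing $p$ and let $H$ act by $k$
on the $k$-th summand. Then $[B,H]=B$, and $[B_0,H]$ has zero diagonal. Hence
$$
|B_0|^2=\langle[B,H],B_0\rangle=\langle[B_1,H],B_0\rangle
\leq(r-1)|B_1||B_0|.
$$
It follows that $|B|^2\leq r^2|B_1|^2$.
\end{proof}

We call $\Gamma$ \emph{$R$-amenable} if for every $q\in S$ the finite set
$\{\gamma\in\Gamma;\ \dist(q,\gamma q)\leq R\}$ generates an amenable group.

\begin{proposition}\label{forms}
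Assume that $\Gamma$ is $4R$-amenable and let $\mathcal B$ be an open ball of
radius $2R$ in $\Gamma\backslash S$. Then there is a smooth real $1$-form on
$f^{-1}(\mathcal B)$ which is locally the differential of a function satisfying
\eqref{bineq}.
\end{proposition}

\begin{proof}
Let $\tilde{\mathcal B}\subset S$ be a ball of radius $2R$ over $\mathcal B$,
with centre $q$. The elements of $\Gamma$ which move $q$ by at most $4R$
generate an amenable group $G$. It fixes a probability measure $\nu$ on the
compact manifold of flags. Hence $\beta=\int db_W\,d\nu(W)$ is a $G$-invariant
closed form on $S$. Two translates $\gamma\tilde{\mathcal B}$ and
$\gamma'\tilde{\mathcal B}$ can only meet if $\gamma^{-1}\gamma'\in G$. So the
forms $\gamma_*\beta$ on the sets $\gamma\tilde{\mathcal B}$ glue to a
$\Gamma$-invariant form on $\Gamma\tilde{\mathcal B}$, whose pull-back under
$\tilde f$ descends to $f^{-1}(\mathcal B)$. The inequalities \eqref{bineq} are
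preserved by averaging.
\end{proof}

The level enters only through the next two statements. The first is a form of
the lemma of Zassenhaus.

\begin{lemma}\label{nilpotent}
Let $q\in S$ and $n>1+e^R$. Then the elements $\gamma\in\on{GL}(r,\ZZ)$ with
$\gamma\equiv1\bmod n$ and $\dist(q,\gamma q)\leq R$ generate a nilpotent
group.
\end{lemma}

\begin{proof}
The matrices $(\gamma-1)/n$ are integral, and their operator norm with respect
to $q$ is at most $(1+e^R)/n<1$. Since the integral matrices form a discrete
set, all sufficiently long products of them vanish. Thus they generate a
nilpotent ring $J$, and our group lies in the nilpotent group $1+J$.
\end{proof}

\begin{proposition}\label{amenable}
If $\Gamma_n$ satisfies the law $w$ and $n$ is sufficiently large in terms of
$r$, $w$ and $R$, then $\Gamma$ is $R$-amenable.
\end{proposition}

\begin{proof}
Let $E=\{\gamma\in\Gamma;\ \dist(q,\gamma q)\leq R\}$. This is a finite
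symmetric set containing $1$. By Breuillard's uniform Tits alternative
\cite[Theorem~1.1]{Bre} there is a number $k=k(r)$ such that either $E$
generates a virtually solvable, hence amenable, group, or $E^k$ contains free
generators $a,b$ of a free group of rank $2$. In the second case put
$u=w(a,b)\neq1$. Maximal cyclic subgroups of a free group are malnormal, so one
of $aua^{-1}$ and $bub^{-1}$ does not commute with $u$. Together with $u$ it
generates a free group of rank $2$. Both generators are congruent to $1$ modulo
$n$ and move $q$ by at most $(|w|+2)kR$, where $|w|$ is the length of $w$. For
large $n$ this contradicts Lemma~(\ref{nilpotent}).
\end{proof}

\begin{rem}
If $\Gamma_n$ has order at most $m$, then the group generated by $E$ is
virtually nilpotent as soon as $n>1+e^{2mR}$. Indeed, its subgroup of elements
congruent to $1$ is generated by words of length less than $2m$ in $E$. Only
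this case occurs in the proof of Theorem~(\ref{main}), which is therefore
independent of \cite{Bre}.
\end{rem}

\section{Partitions of unity}

Throughout this section $Y$ is a normal projective variety of dimension $d$
with klt singularities, and $A$ is a $\QQ$-divisor on $Y$ such that $A$ and
$A-K_Y$ are ample. Let $\alpha\in2\pi c_1(A-K_Y)$ be a smooth K\"ahler form. By
the work of Eyssidieux, Guedj and Zeriahi \cite{EGZ} there is a closed positive
current $T\in2\pi c_1(A)$ with bounded local potentials which is a smooth
K\"ahler metric on $Y_{\rm reg}$ and satisfies
$$
\on{Ric}(T)=-T+\alpha .
$$
Let $(Z,\delta)$ be the metric completion of $(Y_{\rm reg},T)$ and let $\mu$ be
the Riemannian measure, extended by zero to $Z$.

\begin{theorem}[Guo, Song, Sturm]\label{gss}
$(Z,\delta,\mu)$ is a compact $\on{RCD}(-1,2d)$ space.
\end{theorem}

\begin{proof}
This is the case of twisted K\"ahler--Einstein metrics of
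\cite[Theorem~1.1]{GSS}. For smooth $Y$ it is classical. Earlier results on
singular varieties can be found in \cite{Sz} and \cite{FGS}.
\end{proof}

We use this theorem only through the following consequences. From now on $C$
denotes constants which depend only on $d$. We write $\|\cdot\|$ for the norm of
$L^2(\mu)$, $u_B$ for the mean value of $u$ on an open ball $B$, and
$P_t=e^{t\Delta}$ for the heat semigroup. Let $0<s,t\leq10$ and
$u\in W^{1,2}(Z)$.
\begin{enumerate}
\item[(P1)] $\mu(B(x,2s))\leq C\mu(B(x,s))$, see \cite{St}.
\item[(P2)] The mean value of $|u-u_{B(x,s)}|$ on $B(x,s)$ is at most
$Cs\,|\nabla u|_{B(x,2s)}$, see \cite{Ra}.
\item[(P3)] $P_t$ has a continuous kernel $p_t$, and by \cite{JLZ}
$$
C^{-1}e^{-\delta(x,y)^2/3t}\leq\mu(B(x,\sqrt t))\,p_t(x,y)
\leq Ce^{-\delta(x,y)^2/5t}.
$$
\item[(P4)] $|\nabla P_tu|\leq e^tP_t|\nabla u|$, see \cite{Sa}.
\end{enumerate}
For a function $u\geq0$ we put $Mu=\sup_{t>0}P_tu$. Stein's maximal theorem
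\cite[Chapter~III]{Ste} says that $\|Mu\|\leq C\|u\|$. For $t\leq2$ it follows
from (P1) and (P3) that
\begin{align}
u_{B(x,s)}&\leq CP_tu(x)
&&\text{if }\sqrt t\leq s\leq8\sqrt t,\label{mean}\\
P_tu(z)&\leq CP_{4t}u(y)\leq CMu(y)
&&\text{if }\delta(y,z)\leq2\sqrt t.\label{harnack}
\end{align}

Let $U\subset Y_{\rm reg}$ be the complement of a hyperplane section
$\{\sigma=0\}$ in some projective embedding of $Y$. We put
$\psi=\log|\sigma|^2$ and scale $\sigma$ so that $\psi\leq-2$. On $U$ we have
$\ddb\psi=-\omega_{\rm FS}$.

\begin{lemma}\label{cutoff}
There are functions $\eta_k\in C_c^\infty(U)$ which are non-negative, increase
to $1$ and vanish where $\psi\leq-2k$, such that
$$
\|\nabla\eta_k\|^2\leq\int|\Delta\eta_k|\,d\mu=O(1/k).
$$
\end{lemma}

\begin{proof}
Take $\eta_k=\chi(\psi/k)$, where $\chi$ is smooth and non-decreasing, equal to
$0$ on $(-\infty,-2]$ and equal to $1$ on $[-1,\infty)$. The first inequality is
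an integration by parts. Write $\chi=\chi_1-\chi_2$ with smooth convex functions
$\chi_j$ which vanish on $(-\infty,-3]$. The function $\chi_j(\psi/k)$ has
compact support in $U$, so its Laplacian has integral $0$. This Laplacian is
bounded below by a fixed multiple of $-k^{-1}\on{tr}_T\omega_{\rm FS}$, and
$\on{tr}_T\omega_{\rm FS}$ is integrable because $T$ has bounded potentials.
Hence its $L^1$-norm is $O(1/k)$.
\end{proof}

For the rest of this section $f$ is a map from $U$ to an arbitrary metric
space, and $h\geq0$ is a continuous function on $U$ with $\|h\|<\infty$. We
assume that $f$ takes every smooth path $\gamma$ to a path of length at most
$\int_\gamma h$.

The next lemma is a one-sided variant of Haj{\l}asz's pointwise inequality
\cite{Ha}. It will be essential that $g$ is evaluated at only one of the two
points.

\begin{lemma}\label{onesided}
There are a non-negative function $N\in W^{1,2}(Z)$, continuous on $U$, and a
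function $g:U\to[0,\infty]$ such that $\|\nabla N\|+\|g\|\leq C\|h\|$ and
$$
\dist(f(y),f(z))\leq N(z)-N(y)+g(y)\,\delta(y,z)
$$
for all $y,z\in U$ with $0<\delta(y,z)\leq1$.
\end{lemma}

\begin{proof}
For $0<t\leq1$ we put
$$
I_t=\int_0^t\tau^{-1/2}P_\tau h\,d\tau,\qquad I=I_1.
$$
Since $h$ is integrable and locally bounded on $U$, (P1) and (P3) show that the
continuous functions $P_\tau h$, $\tau\leq1$, are locally uniformly bounded on
$U$. Hence $I$ is continuous on $U$. We have
$\int_0^1\tau^{-1/2}e^{-\lambda\tau}d\tau\leq\sqrt{\pi/\lambda}$. By the
spectral theorem $I\in W^{1,2}(Z)$ and $\|\nabla I\|\leq\sqrt\pi\,\|h\|$.

Now fix $y$ and $z$ and put $s=\delta(y,z)$, $t=s^2$ and $s_j=2^{-j}s$. The
function
$$
u(x)=\min\{\dist(f(y),f(x)),\ \dist(f(y),f(z))\}
$$
is bounded and locally Lipschitz on $U$ with $|\nabla u|\leq h$. By
Lemma~(\ref{cutoff}) it is the limit of the functions $\eta_ku$ in
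$W^{1,2}(Z)$. We compare its mean values on the balls $B(y,2s_j)$ and
$B(z,2s_j)$ by means of (P1) and (P2), using $B(z,s)\subset B(y,2s)$ to pass
from $y$ to $z$. This gives
$$
u(z)-u(y)\leq C\sum_{j\geq0}s_j\left(h_{B(y,4s_j)}+h_{B(z,4s_j)}\right).
$$
Applying \eqref{mean} at all times between $s_{j+1}^2$ and $s_j^2$ we obtain
\begin{equation}\label{tails}
\dist(f(y),f(z))\leq C_1\left(I_t(y)+I_t(z)\right)
\end{equation}
with $C_1=C_1(d)$. Clearly $I_t(y)\leq2s\,Mh(y)$.

To estimate $I_t(z)$ we use the semigroup property, which gives
\begin{equation}\label{identity}
I-P_tI=I_t-\int_t^{1+t}\kappa(\tau)P_\tau h\,d\tau .
\end{equation}
Here $\kappa(\tau)=(\tau-t)^{-1/2}-\tau^{-1/2}\mathbf 1_{\tau\leq1}$ is
non-negative and has integral $2s$. We evaluate \eqref{identity} at $z$, using
\eqref{harnack}, and at $y$, and find
\begin{align*}
I_t(z)&\leq I(z)-P_tI(z)+Cs\,Mh(y),\\
I(y)-P_tI(y)&\leq2s\,Mh(y).
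\end{align*}
By the definition of $\delta$ the points $y$ and $z$ are joined by a path in
$Y_{\rm reg}$ of length less than $2s$. On $B(y,2s)$ we have
$|\nabla P_tI|\leq CM|\nabla I|(y)$ by (P4) and \eqref{harnack}. Hence
$$
P_tI(y)-P_tI(z)\leq Cs\,M|\nabla I|(y).
$$
The sum of the last three inequalities is
$$
I_t(z)\leq I(z)-I(y)+Cs\left(Mh+M|\nabla I|\right)(y).
$$
In view of \eqref{tails} we can take $N=C_1I$ and $g=C(Mh+M|\nabla I|)$.
\end{proof}

\begin{proposition}\label{partition}
For every $R>0$ there is a locally finite partition of unity $(\phi_i)$ on $U$
by continuous functions in $W^{1,2}_{\rm loc}$ such that every set
$f(\on{supp}\phi_i)$ has diameter at most $R$ and
$$
\Big\|\sum_i|\nabla\phi_i|\Big\|^2\leq C_2\left(\mu(Z)+R^{-2}\|h\|^2\right).
$$
The constant $C_2$ depends only on $d$.
\end{proposition}

\begin{proof}
We first cut $U$ along the level sets of $N$. For integers $m\geq0$ put
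$$
\rho_m=\max(0,1-|8N/R-m|),\qquad U_m=\{x\in U;\ \rho_m(x)>0\}.
$$
The $\rho_m$ form a locally finite partition of unity with
$\sum|\nabla\rho_m|\leq16|\nabla N|/R$. On $U_m$ the function $N$ varies by at
most $R/4$. For $x\in U$ let
$$
s_m(x)=\sup\{s\leq1;\ \on{diam}f(U_m\cap B(x,s))\leq R\}.
$$
This function is $1$-Lipschitz, and it is positive because $f$ is continuous.
If $y,z\in U_m$ and $\delta(y,z)<\min(1,R/(4g(y)))$, then
$\dist(f(y),f(z))\leq R/2$ by Lemma~(\ref{onesided}). Hence
\begin{equation}\label{radius}
1/s_m\leq1+4g/R\qquad\text{on }U_m.
\end{equation}

Next we fix $m$ and take a Whitney partition for the function $s_m$. Choose a
maximal set of points $x_j\in U$ such that the balls $B(x_j,a_j/20)$,
$a_j=s_m(x_j)$, are disjoint. By maximality and the Lipschitz property the balls
$B(x_j,a_j/8)$ cover $U$. On $B(x_j,a_j/2)$ the function $s_m$ lies between
$a_j/2$ and $3a_j/2$. Hence (P1) shows that the balls $B(x_j,a_j/2)$ form a
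locally finite cover of $U$ of multiplicity at most $C$. The functions
$\max(0,1-4\delta(\cdot,x_j)/a_j)$ have sum at least $1/2$. Dividing by this
sum we obtain a partition of unity $(\chi_{mj})_j$ on $U$ with
$$
\on{supp}\chi_{mj}\subset B(x_j,a_j/2),\qquad
\sum_j|\nabla\chi_{mj}|\leq C/s_m .
$$

Put $\phi_{mj}=\rho_m\chi_{mj}$. By the definition of $s_m$ and the continuity
of $f$, the image of the support of $\phi_{mj}$ has diameter at most $R$. By
\eqref{radius}
$$
\sum_{m,j}|\nabla\phi_{mj}|\leq16|\nabla N|/R+C(1+4g/R),
$$
and the claim follows from Lemma~(\ref{onesided}).
\end{proof}

\section{A Schwarz lemma}

We now combine the two preceding sections. Let $\VV$ be a variation on a smooth
Zariski open subset $U$ of a normal projective variety $Y$. We say that the
Griffiths bundle \emph{descends} to $Y$ if there is a $\QQ$-line bundle on $Y$
whose pull-back to a normal crossing compactification of $U$ dominating $Y$ is
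the Griffiths bundle. This bundle on $Y$ is again denoted by $L$.

\begin{theorem}\label{schwarz}
For every $d$ there is an integer $c(d)$ with the following property. Let $Y$ be
a projective klt variety of dimension $d$ and let $A$ be a $\QQ$-divisor such
that $A$ and $A-K_Y$ are ample. Let $\VV$ be a variation of rank at most $r$ on
a smooth Zariski open subset whose Griffiths bundle descends to $Y$. If
$\Gamma$ is $c(d)r^{7/2}$-amenable, then
$$
L.A^{d-1}\leq c(d)\,r^7A^d.
$$
\end{theorem}

\begin{proof}
We can assume that the rank is $r$. Shrinking $U$ changes neither $\Gamma$ nor
$L$, so we can also assume that we are in the situation of Section~2. Put
$h^2=\on{tr}_T\omega$. Then $\omega\leq h^2T$, i.e.\ the map
$f:U\to\Gamma\backslash S$ expands lengths by a factor of at most $h$.

We first compute $\|h\|$. Let $\omega_0/2\pi$ be the Chern form of a smooth
metric on $L$ over $Y$. On $U$ we have $\omega=\omega_0+\ddb u$, and
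$u=O(\log|\psi|)$ by the growth of the Hodge metric. Lemma~(\ref{cutoff}) gives
$$
\int\eta_k\,\ddb u\wedge T^{d-1}=\int u\,\ddb\eta_k\wedge T^{d-1}
=O\left(\frac{\log k}{k}\right).
$$
The powers of $T$ put no mass on $Y\setminus U$, since the potentials of $T$ are
bounded. Letting $k\to\infty$ we obtain
$\int_U\omega\wedge T^{d-1}=(2\pi)^dL.A^{d-1}$, and also
$\int_UT^d=(2\pi)^dA^d$. In particular $\|h\|$ is finite and
\begin{equation}\label{energy}
\frac{\|h\|^2}{\mu(Z)}=d\,\frac{L.A^{d-1}}{A^d}.
\end{equation}

Define $R$ by $R^2=C_2r^7$. For a suitable choice of $c(d)$ the group $\Gamma$
is $4R$-amenable. Let $(\phi_i)$ be the partition of unity from
Proposition~(\ref{partition}). Each set $f(\on{supp}\phi_i)$ lies in an open
ball of radius $2R$. Let $\xi_i$ be the vector field which is dual, with respect
to $T$, to the form given by Proposition~(\ref{forms}) for this ball. It is
defined in a neighbourhood of $\on{supp}\phi_i$. Since
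$\Delta b=2\on{tr}_T\ddb b$, the inequalities \eqref{bineq} give
$$
|\xi_i|\leq2r^{3/2}h,\qquad\on{div}\xi_i\geq4r^{-2}h^2.
$$
The vector field $\xi=\sum\phi_i\xi_i$ is defined on all of $U$ and satisfies
$$
|\xi|\leq2r^{3/2}h,\qquad
\on{div}\xi\geq4r^{-2}h^2-2r^{3/2}h\sum|\nabla\phi_i|.
$$
Now $|\int\eta_k\on{div}\xi\,d\mu|\leq\|\nabla\eta_k\|\,\|\xi\|$ tends to $0$.
Together with the Cauchy--Schwarz inequality this shows that
$$
\|h\|^2\leq\frac{r^7}{4}\Big\|\sum|\nabla\phi_i|\Big\|^2
\leq\frac{C_2r^7}{4}\mu(Z)+\frac14\|h\|^2 .
$$
Hence $\|h\|^2\leq C_2r^7\mu(Z)$, and the theorem follows from \eqref{energy}.
\end{proof}

\begin{corollary}\label{line}
There is a number $n_1(r,w)$ with the following property. Let $\VV$ be a
variation of rank at most $r$ on a Zariski open subset of $\PP^1$ such that
$\Gamma_n$ satisfies the law $w$ for some $n\geq n_1(r,w)$. Then $\deg L=0$ and
$\theta=0$.
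\end{corollary}

\begin{proof}
By Proposition~(\ref{amenable}) we can apply Theorem~(\ref{schwarz}) to
$Y=\PP^1$. Here $A$ can have arbitrarily small positive degree. Hence
$\int\omega=2\pi\deg L=0$.
\end{proof}

\section{Rational curves and minimal models}

We return to the notation of the introduction. In order to let $A$ tend to the
canonical divisor in Theorem~(\ref{schwarz}), we need a model to which $L$
descends and on which the canonical divisor is nef. As in the proofs of nefness
on Siegel modular varieties (cf.\ \cite{Hu}), curves in the boundary are treated
separately by means of the data which the boundary inherits.

\begin{proposition}\label{rational}
Assume that $\Gamma_n$ satisfies the law $w$ for some $n\geq n_1(r,w)$. Then
$L.E=0$ for every rational curve $E\subset X$.
\end{proposition}

\begin{proof}
If $E$ meets $U$, we apply Corollary~(\ref{line}) to the normalization of $E$.

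Now let $E\subset D$. Cutting with general hypersurfaces of large degree through
$E$, we find an irreducible surface in $X$ which meets $U$, contains $E$ and is
smooth at the general point of $E$. We adjoin a suitable root of a rational
function which vanishes to order one along $E$, and resolve singularities. This
gives a smooth projective surface $\Sigma_1\to X$ with simple normal crossing
boundary. One boundary component $E_1\cong\PP^1$ maps birationally to $E$, and
the monodromy around $E_1$ is unipotent.

Let $W_\bullet$ be the weight filtration of this monodromy. By Schmid's theorems
\cite[(4.12), (6.16)]{Sch} the graded pieces $\on{Gr}^W_k$ of the limit mixed
Hodge structures form polarizable variations on a Zariski open subset of $E_1$.
The lattices $W_k\cap\VV_\ZZ$ are saturated. Hence the monodromy group of
$\on{Gr}^W_k$ modulo $n$ is a subquotient of $\Gamma_n$ and satisfies the law
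$w$. By Corollary~(\ref{line}) the Hodge filtration of $\on{Gr}^W_k$ is flat.

Let $\Sigma_2\to\Sigma_1$ be a smooth finite Kawamata cover on which all local
monodromies are unipotent, and let $E_2$ be a boundary component over $E_1$. On
an open subset of $E_2$ the graded limit variations are pulled back from $E_1$,
so their Hodge filtrations are flat as well. Let $\mathcal V$ be the restriction
of the canonical extension to $E_2$. The residue along $E_2$ has constant Jordan
type. Thus $W_\bullet$ is a filtration of $\mathcal V$ by subbundles, and every
$\on{Gr}^W_k\mathcal V$ carries a logarithmic connection with nilpotent
residues. The bundle $F^p|_{E_2}$ is a successive extension of subsheaves of the
bundles $\on{Gr}^W_k\mathcal V$. The saturations of these subsheaves are
preserved by the connection and therefore have degree $0$. Hence
$\deg F^p|_{E_2}\leq0$ for all $p$, and so $L.E\leq0$. Since $L$ is nef, the
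proposition follows.
\end{proof}

\begin{proposition}\label{model}
Assume in addition that $\VV$ is generically immersive. Then $X$ is birational
to a projective variety $Y$ with terminal singularities such that the Griffiths
bundle descends to $Y$ and $K_Y$ is nef.
\end{proposition}

\begin{proof}
We run a minimal model program which is trivial on $L$, as in \cite{BZ}. Let
$kL$ be Cartier and choose an integer $a>2dk$ such that $K_X+aL$ is big. Since
$L$ is nef and big, $aL$ is $\QQ$-linearly equivalent to a big klt boundary. By
\cite[Corollary~1.4.2]{BCHM} a minimal model program with scaling for $K_X+aL$
ends with a model $Y$ on which this divisor is nef.

Suppose that at some step the variety is terminal and $kL$ is nef and Cartier.
The extremal ray of this step is then $K$-negative. By the cone theorem
\cite[Theorem~3.7]{KM} it is spanned by a curve $E$ with $-K.E\leq2d$. Thus
$0\leq aL.E<2d$, which forces $L.E=0$. By the same theorem $kL$ is the pull-back
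of a Cartier divisor under the contraction. So the next variety is again
terminal and $kL$ is again nef and Cartier. By induction $Y$ is terminal, and
the bundles $L$ on $X$ and on $Y$ have the same pull-back to a common resolution
$X'$. We can take $X'$ to be a normal crossing compactification of an open
subset of $U$. Hence the Griffiths bundle descends to $Y$.

If $K_Y$ is not nef, there is a rational curve $E\subset Y$ with $K_Y.E<0$.
Then $L.E>0$, because $K_Y+aL$ is nef. By a theorem of Hacon and McKernan a
resolution of a klt variety has a section over every curve
(\cite{HM1}, Corollary~1.10 in the arXiv version). Thus $E$ is the image of a
rational curve in $X'$. This contradicts Proposition~(\ref{rational}), applied
to $X'$.
\end{proof}

\begin{proof}[Proof of Theorems (\ref{law}) and (\ref{main})]
At a general point $\theta$ embeds the tangent space of $U$ into a space of
$r\times r$ matrices, so $d\leq r^2$. Let $c$ be the maximum of
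$c(1),\dots,c(r^2)$. We take $n\geq n_1(r,w)$ so large that
Proposition~(\ref{amenable}) applies with $R=cr^{7/2}$. This condition depends
only on $r$ and $w$.

Let $Y$ be the model from Proposition~(\ref{model}) and let $H$ be ample on $Y$.
For rational $t>0$ the divisor $A=K_Y+tH$ is ample. Theorem~(\ref{schwarz}) and
the inequality of Khovanskii and Teissier \cite[Theorem~1.6.1]{La} give
$$
(L^d)^{1/d}(A^d)^{(d-1)/d}\leq L.A^{d-1}\leq cr^7A^d .
$$
Hence $A^d\geq(cr^7)^{-d}L^d$. Letting $t\to0$ we obtain
$$
K_Y^d\geq(cr^7)^{-d}L^d>0,\qquad L.K_Y^{d-1}\leq cr^7K_Y^d .
$$
Since $Y$ is terminal and $K_Y$ is nef, $X$ is of general type. For
$\eps=1/(2cr^9)$ we have $K_Y^d>d\,\eps L.K_Y^{d-1}$. By Siu's criterion
\cite[Theorem~2.2.15]{La} the divisor $K_Y-\eps L$ is big. Its pull-back to $X'$
differs from $K_{X'}-\eps L$ by the effective discrepancy divisor. Hence
$K_{X'}-\eps L$ is big, and so is its direct image $K_X-\eps L$.

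It remains to bound the volume. Assume that it is less than $v$. By \cite{HM2}
and \cite{Ta} there is an integer $m$, depending only on $r$, such that $|mK_X|$
defines a birational map. The image has degree at most $e=m^{r^2}v$. A general
linear curve section of the image, followed by a projection, gives a smooth
affine curve $E\subset U$ on which $\theta\neq0$, together with a finite \'etale
map of degree $e'\leq e$ from $E$ to an open subset of $\PP^1$. The direct image
of $\VV|_E$ is a variation of rank at most $er$ with non-zero Higgs field. Its
monodromy group modulo $n$ lies in the wreath product
$\Gamma_n^{e'}\rtimes\mathfrak S_{e'}$ and therefore satisfies the non-trivial
law $w'=w(x^{e!},y^{e!})$. By Corollary~(\ref{line}) this is impossible for
$n\geq n_1(er,w')$.
\end{proof}

\begin{proof}[Proof of the corollaries]
For Corollary~(\ref{cor1}) we apply Theorem~(\ref{main}) to the smooth locus of
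the subvariety.

In Corollary~(\ref{cor2}) the period map goes to the quotient of the period
domain by the principal congruence subgroup of level $n$, which acts freely. By
\cite[Theorem~1.1]{BBT} it is the composition of a dominant morphism to a
quasi-projective variety and a closed immersion. The smooth locus of this
variety carries a generically immersive variation of rank $r$ and level $n$, so
it is of general type. A variety of Kodaira dimension $0$ is special and hence
dominates no variety of general type of positive dimension \cite{Cam}.

Finally, by a classical theorem of Zassenhaus the derived length of a solvable
subgroup of $\on{GL}(r,\ZZ/\ell)$ is bounded in terms of $r$. All these groups
therefore satisfy a common law, and Corollary~(\ref{cor3}) follows from
Theorem~(\ref{law}).
\end{proof}

\begin{rem}\label{dwork}
No level works for all ranks. Let $\ell$ be an odd prime and let $a$ and $b$ be
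the companion matrices of $(x-1)^{\ell-1}$ and $(x^\ell-1)/(x-1)$. They generate
the monodromy of an integral hypergeometric local system on
$\PP^1\setminus\{0,1,\infty\}$, with local monodromy $a^{-1}b$ at $1$
\cite{BH}. Since $a\equiv b\bmod\ell$ and $b^\ell=1$, its pull-back under
$t\mapsto t^\ell$ is trivial modulo $\ell$. Over $\QQ$ this pull-back is the
invariant part of the middle cohomology of the Dwork pencil of degree $\ell$
\cite{HST}. It is thus a non-constant variation of rank $\ell-1$ and level
$\ell$ on a rational curve, and $n_0(\ell-1,1)>\ell$. In the other direction
our proof gives general type for every level $n>1+\exp(cr^{7/2})$, where
$c=\max(c(1),c(d))$. We do not know the true order of growth in $r$.
\end{rem}

\end{document}
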